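\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cell}{\mathcal C}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title[Coulomb's law for monomers in dimension three and higher]{Coulomb's law for monomers in dimer systems\\ of dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gaps in a planar sea of dimers interact like two-dimensional electric charges. We prove a counterpart of this in every dimension $d\geq3$, for dimers on the tessellation by simplices that generalizes the triangular lattice, each simplex being taken with multiplicity $N$. The logarithm of the correlation of distant monomers is a constant minus a Coulomb energy $\kappa\sum_{i<j}q_iq_j|x_i-x_j|^{2-d}$, with $\kappa>0$ and with relative error $o(1)$ in each term. For monomers in general position, the relative change in correlation under a microscopic displacement is given by the electric field. In three dimensions the inverse square force thus arises as an entropic force. These results hold whenever a single monomer has non-zero correlation. We show that this is so for each $d\geq3$ if $N$ is large enough, and for $N=1$ if $d$ is large enough.
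\end{abstract}

\maketitle

\section{Introduction}

The triangular lattice is cut out of the plane by three families of parallel mirrors. The analogous arrangement in $\R^d$ cuts space into congruent simplices, which come in two orientations. The analog of a lozenge is the union of two simplices that share a face. Remove a few simplices, and tile the rest of space by such pairs. Then one can ask:

\medskip
(1) How does the number of tilings depend on the positions of the gaps, when these are far apart?

\smallskip
(2) By what factor does it change when one gap is displaced by a fixed vector?

\medskip
For $d=2$ the answers come from electrostatics. Ciucu \cite{C1,C2} showed, for large families of gaps, that the answer to (1) is the exponential of a logarithmic Coulomb energy, and Dub\'edat \cite{Dub} treated monomers on the square lattice. In \cite{C4} Ciucu showed that the answer to (2) is given by the electric field, and interpreted the electrostatic force as an entropic one. All these proofs rely on exact formulas that require planarity.

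The parallel with physics leads one to expect a potential $1/r$ and a force $1/r^2$ in three dimensions. Ciucu raised the three-dimensional question in \cite{C1}, and Huse, Krauth, Moessner and Sondhi \cite{HKMS} predicted a $1/r$ interaction of monomers on the cubic lattice. The closest rigorous results we know concern the leading term: the correlation of two monomers does not tend to zero (Salmhofer and Seiler \cite{SS}, Taggi \cite{Tag}; see also \cite{KTW}). The Coulomb interaction is the correction to this term. We know of no earlier proof of its asymptotics for a dimer model in dimension $d\geq3$.

In this paper we answer both questions for unit gaps, or monomers. Theorem \ref{tA} gives Coulomb's law, with the superposition principle, and Theorem \ref{tB} gives the force. We allow each simplex to be present in $N$ copies, as in the multinomial dimer model \cite{KP,KW}; the number $N$ is fixed throughout. The only hypothesis is that one monomer has non-zero correlation. Theorem \ref{tC} verifies it for every $d\geq3$ when $N$ is large, and for $N=1$ when $d$ is large. For $d=3$ and $N=1$ we have not been able to verify it, and our results do not cover the cubic lattice.

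The proof has three parts. First, the Heilmann--Lieb identity \cite{HL} writes the interaction of two monomers as a sum of squares over paths. We derive two exact identities from it. One reduces $n$ monomers to pairs, and the other expresses the interaction through the probability that a random path visits a vertex. Second, we use the random path to show that like and unlike charges interact with the same strength. Third, the model is reflection positive in every mirror of the tessellation, and this forces the pair interaction to be asymptotic to a multiple of $|x|^{2-d}$.

The correlation of gaps was introduced by Fisher and Stephenson \cite{FS}. Our use of reflection positivity builds on \cite{FSS,FILS} and, for dimers, on \cite{SS}; the monotonicity in the scale that it provides is used for the Ising model in \cite{ADC}. That reflection positivity in several directions can force rotational invariance was recently shown for spin models in \cite{Qiu,URI}; see \cite{DKLM} for related use of spectral representations. The random path is a flow on Godsil's path tree \cite{God}. Correlation inequalities for dimers on general graphs are proved in \cite{HLRU}, and a variational principle on $\Z^3$ in \cite{CSW}.

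\section{Definitions and statement of results}

Let $d\geq3$, $D=d+1$ and $E=\{x\in\R^{d+1}:\sum x_i=0\}$. The {\it roots} are the vectors $e_i-e_j$, $i\neq j$. They generate a lattice $Q$. The {\it mirrors} are the hyperplanes $\{\al\cdot x=n\}$, with $\al$ a root and $n\in\Z$. They cut $E$ into simplices called {\it alcoves}, which we identify with their barycenters. Two alcoves are adjacent if they share a face. The resulting graph is bipartite, and we let the {\it charge} $q$ be $+1$ on one class and $-1$ on the other. For $d=2$ this graph would be the hexagonal lattice. For $d=3$ it is the sodalite net, the edge graph of the tiling of space by truncated octahedra.

We use the following standard facts \cite{Hum}. The group $W$ generated by the reflections in the mirrors acts simply transitively on the alcoves, and each reflection reverses charges. The translations in $W$ form the lattice $Q$, and $\al\cdot Q=\Z$ for each root $\al$. The stabilizer $W_0$ of the origin permutes the coordinates. The alcoves having the origin as a vertex form a connected set $\cell$, whose translates by $Q$ (the {\it cells}) partition the alcoves. An alcove has $D$ faces, no two of them parallel, and each is orthogonal to exactly $d-2$ others.

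Fix $N\geq1$. The graph $G$ has vertices $(x,i)$, where $x$ is an alcove and $1\leq i\leq N$. Two vertices are joined if their alcoves are adjacent. A vertex inherits the position and the charge of its alcove. For $N=1$ the perfect matchings of $G$ are the tilings described in the introduction.

Given positive {\it activities} $z_v$ and a finite set of vertices $\Lambda$, let $Z_z(\Lambda)$ be the sum, over all matchings of $\Lambda$, of the product of the activities of the unmatched vertices. For a finite set $S$ put
\[
\psi_z(S)=\lim_{\Lambda\uparrow G}\frac{Z_z(\Lambda\setminus S)}{Z_z(\Lambda)}.
\]
The limit exists if $z$ is bounded and bounded away from zero (Section 3). We write $\psi_\la$ when $z\equiv\la$, and $m_\la=\psi_\la(v)$. We will see that $m_\la\leq1$ and that
\[
m=\lim_{\la\downarrow0}m_\la
\]
exists. The density $\la m_\la$ of unmatched vertices tends to zero, so $\la\downarrow0$ is the close packing limit.

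Fix any sequence $\la\downarrow0$ along which all the $\psi_\la(S)$ converge in $[0,\infty]$. The {\it correlation} $\omega(S)$ of monomers placed at $S$ is this limit. The definition applies to any total charge, and $\omega(v)=m$. Limits $\la\to0$ are taken along this sequence from now on.

\begin{theo}\label{tA}
Suppose $m>0$. There is a constant $\kappa>0$ with the following property. Fix $n$, and let $v_1,\dotsc,v_n$ be vertices with positions $x_i$ and charges $q_i$. Then, as $\min_{i\neq j}|x_i-x_j|\to\infty$,
\begin{equation}\label{eA}
\omega(v_1,\dotsc,v_n)=m^n\exp\Bigl(-\kappa\sum_{i<j}\frac{q_iq_j}{|x_i-x_j|^{d-2}}\,(1+o(1))\Bigr),
\end{equation}
where each term of the sum has its own $o(1)$, uniform over all positions.
\end{theo}

Following \cite{C4}, for $a\in Q$ define the relative change in correlation
\[
T_a=\frac{\omega(v_1+a,v_2,\dotsc,v_n)}{\omega(v_1,v_2,\dotsc,v_n)}-1 .
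\]

\begin{theo}\label{tB}
Suppose $m>0$. Let the charges $q_i$ be fixed, and let $x_i/R\to\xi_i$ as $R\to\infty$, with the $\xi_i$ distinct. Assume that the roots $\al$ satisfying $\al\cdot(\xi_1-\xi_j)\neq0$ for all $j\geq2$ span $E$. Then for each fixed $a\in Q$
\begin{equation}\label{eB}
T_a=\frac{q_1\,{\bf T}\cdot a}{R^{d-1}}+o\Bigl(\frac1{R^{d-1}}\Bigr),
\qquad
{\bf T}=\kappa(d-2)\sum_{j=2}^nq_j\frac{\xi_1-\xi_j}{|\xi_1-\xi_j|^d}.
\end{equation}
\end{theo}

Let $\Pi$ be the transition operator of simple random walk on the alcoves, and $\nu$ its spectral measure at an alcove. Put
\[
I_d=\int\frac{|t|}{1-|t|}\,d\nu(t).
\]

\begin{theo}\label{tC}
We have $m^2\geq(N-I_d)/(DN^2)$. Moreover $I_d$ is finite for all $d\geq3$, and $I_d\to0$ as $d\to\infty$. In particular Theorems $\ref{tA}$ and $\ref{tB}$ apply whenever $N>I_d$, and they apply to $N=1$ for all large $d$.
\end{theo}

\noindent{\it Remark $1$.} Up to a constant, ${\bf T}$ is the electric field of the charges $q_2,\dotsc,q_n$ at $\xi_1$. The assumption on the $\xi_i$ always holds for $n=2$, and holds on a dense open set of positions for every $n$.

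\medskip
\noindent{\it Remark $2$.} The distances in \eqref{eA} need not be comparable. So a sparse cluster of monomers acts on distant ones through its total charge, up to an error that is small compared with the effect of one monomer.

\medskip
Implicit constants in $\lesssim$ and $O(\cdot)$ may depend on $d$, $N$, $m$, $n$ and the order of a difference. Unless we say otherwise, they do not depend on $\la$, which is assumed small.

\section{Reducing to sums over paths}

In this section $\la\leq z\leq3$, and we write $\psi$ for $\psi_z$. Juxtaposition denotes union, and $\psi$ of a list with a repeated vertex is zero. Distinguishing how a vertex $v\notin S$ is covered gives
\begin{equation}\label{rec}
\psi(S)=z_v\psi(Sv)+\sum_{w\sim v}\psi(Svw).
\end{equation}
In terms of $r_S(v)=\psi(Sv)/\psi(S)$ this reads
\begin{equation}\label{recr}
1/r_S(v)=z_v+\sum_{w\sim v}r_{Sv}(w).
\end{equation}
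In a finite graph it follows that $r_S(v)\leq1/\la$, and that \eqref{recr} is a uniform contraction in the variables $\log r$. Hence changes in the graph or in the activities far from $v$ have an exponentially small effect on $r_S(v)$, at a rate depending on $\la$. We refer to this as {\it locality}. It shows that $\psi$ exists and does not depend on the exhaustion.

Below, $P$ runs over self-avoiding paths, and $P^-$ is $P$ without its last vertex. Define
\[
c(u,v)=\sum_{P:u\to v}\psi(P)^2 .
\]
This includes $c(u,u)=\psi(u)^2$. The Heilmann--Lieb identity \cite{HL} states that
\begin{equation}\label{HL}
\psi(u)\psi(v)-\psi(uv)=q_uq_v\,c(u,v).
\end{equation}
(Expand $Z(\Lambda)$ and $Z(\Lambda\setminus v)$ at $u$ and use induction.) Therefore $\partial\psi(u)/\partial z_v=-q_uq_vc(u,v)$. For adjacent $u,v$ the number $\psi(uv)$ is the probability of a dimer, so \eqref{HL} gives $m_\la\leq1$.

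If $P$ ends at $v$, then \eqref{rec} gives
\begin{equation}\label{flow}
\psi(P^-)\psi(P)=z_v\psi(P)^2+\sum_{w\sim v}\psi(P)\psi(Pw).
\end{equation}
Thus there is a {\it random path} from $u$ which begins with $P$ with probability $\psi(P^-)\psi(P)/\psi(u)$, and equals $P$ with probability $z_v\psi(P)^2/\psi(u)$. At each step it stops with probability bounded below in terms of $\la$. So the path sums of this section converge exponentially, and finite volume identities pass to the limit. Also
\begin{equation}\label{ward}
\sum_vz_vc(u,v)=\psi(u).
\end{equation}
Let $V(u,v)$ be the probability that the random path from $u$ visits $v$.

\begin{lem}\label{lpath}
For all $u,v,w$,
\begin{equation}\label{ell2}
\sum_{P:u\to v}\Bigl(\psi(P)-\frac{\psi(Pw)}{\psi(w)}\Bigr)^2=\frac{c(u,w)\,c(w,v)}{\psi(w)^2}.
\end{equation}
For $u\neq v$,
\begin{equation}\label{visit}
2\psi(u)V(u,v)=z_vc(u,v)+\sum_{w\sim v}\bigl[\psi(v)c(u,w)+\psi(w)c(u,v)\bigr].
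\end{equation}
\end{lem}

\begin{proof}
Increase $z_w$ by $t$ in \eqref{HL} and clear denominators. This gives
\begin{multline*}
q_uq_v\sum_{P:u\to v}\bigl(\psi(P)+t\psi(Pw)\bigr)^2
=\bigl(\psi(u)+t\psi(uw)\bigr)\bigl(\psi(v)+t\psi(vw)\bigr)\\
-\bigl(1+t\psi(w)\bigr)\bigl(\psi(uv)+t\psi(uvw)\bigr),
\end{multline*}
an identity of polynomials in $t$. At $t=-1/\psi(w)$ it becomes \eqref{ell2}, by \eqref{HL}.

Comparing the coefficients of $t$ gives
\[
2q_uq_v\sum_{P:u\to v}\psi(P)\psi(Pw)=\bigl[\psi(v)\psi(uw)-\psi(w)\psi(uv)\bigr]+\bigl[\psi(u)\psi(vw)-\psi(uvw)\bigr].
\]
For $w\sim v$ the first bracket equals $q_uq_v[\psi(v)c(u,w)+\psi(w)c(u,v)]$, by \eqref{HL}. By \eqref{rec}, the second bracket sums over $w\sim v$ to $-z_vq_uq_vc(u,v)$. Now sum \eqref{flow} over the paths from $u$ to $v$.
\end{proof}

Since $\psi(Pw)=0$ for $w\in P$, identity \eqref{ell2} implies
\begin{equation}\label{BK}
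\sum_{P:u\to v,\ w\in P}\psi(P)^2\leq\frac{c(u,w)\,c(w,v)}{\psi(w)^2}.
\end{equation}

\begin{lem}\label{lone}
Let $f\geq0$ be supported on the vertices of one charge.

{\rm(a)} For every $u$, the sum $\sum_vf_v\,c_{z+tf}(u,v)$ is non-increasing in $t\geq0$.

{\rm(b)} If $u$ has that same charge, the laws of the random path from $u$ for the activities $z$ and $z+f$ are within total variation distance $\bigl(1-\psi_{z+f}(u)/\psi_z(u)\bigr)^{1/2}$.
\end{lem}

\begin{proof}
Say the charge is $+1$. In a finite graph, induction using \eqref{recr} shows that $1/r_S(v)$ for $q_v=1$, and $r_S(v)$ for $q_v=-1$, are concave and non-decreasing in $t$. Indeed, the maps $(\rho_i)\mapsto z+tf+\sum\rho_i$ and $(\rho_i)\mapsto(z+\sum1/\rho_i)^{-1}$ preserve these properties. So $\psi_{z+tf}(u)$ is either convex and non-increasing, or concave and non-decreasing. The sum in (a) is the absolute value of its derivative.

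For (b) write $\psi'=\psi_{z+f}$. Let $F(P)=\psi'(P)\psi(P^-)$ if the last vertex $v$ of $P$ is positive, and $F(P)=\psi(P)\psi'(P^-)$ otherwise. Since $f$ vanishes on negative vertices, \eqref{rec} gives in both cases
\[
F(P)=z_v\psi(P)\psi'(P)+\sum_{w\sim v}F(Pw).
\]
The first term on the right is at least a fixed fraction of $F(P)$. Hence the sum of $z_v\psi(P)\psi'(P)$ over all paths from $u$ equals $F(u)=\psi'(u)$. The Hellinger affinity $\sum\sqrt{pp'}$ of the two laws is therefore at least $(\psi'(u)/\psi(u))^{1/2}$. Finally, total variation distance is at most $(1-(\sum\sqrt{pp'})^2)^{1/2}$.
\end{proof}

\section{Consequences of reflection positivity}

Let $z\equiv\la$. Introduce commuting variables $\phi_v$ with $\phi_v^2=0$, and let $\langle\cdot\rangle$ be the linear functional with $\langle\prod_{v\in S}\phi_v\rangle=\psi_\la(S)$. For alcoves $x,y$ set
\[
\Phi_x=\sum_i\phi_{(x,i)},\qquad C(x,y)=\sum_{i,j}c\bigl((x,i),(y,j)\bigr).
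\]
The kernel $C$ is non-negative, symmetric and $W$-invariant. By \eqref{HL},
\begin{equation}\label{cov}
\langle\Phi_x\Phi_y\rangle-\langle\Phi_x\rangle\langle\Phi_y\rangle=-q_xq_yC(x,y).
\end{equation}

Let $H$ be a mirror with reflection $r$. Let $\theta=\theta_H$ be the antilinear automorphism $\phi_{(x,i)}\mapsto\phi_{(rx,i)}$. In a finite symmetric set $\Lambda$, the number $Z_\la(\Lambda\setminus S)$ is the coefficient of $\prod_{v\in\Lambda}\phi_v$ in
\[
\prod_{v\in S}\phi_v\cdot\exp\Bigl(\sum_{\{u,v\}:\,u\sim v}\phi_u\phi_v+\la\sum_v\phi_v\Bigr).
\]
The edges crossing $H$ contribute
\[
\prod_x\exp(\Phi_x\Phi_{rx})=\prod_x\sum_{n_x}\frac{\Phi_x^{n_x}\Phi_{rx}^{n_x}}{n_x!},
\]
where $x$ runs over the alcoves on one side that have a face in $H$. So for polynomials $F,F'$ in the variables on that side,
\begin{equation}\label{RP}
Z_\la(\Lambda)\,\langle F\,\theta F'\rangle_\Lambda=\sum_{\bf n}F_{\bf n}\overline{F'_{\bf n}}.
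\end{equation}
Here $F_{\bf n}$ is the top coefficient, in that half of $\Lambda$, of $F\prod_x(\Phi_x^{n_x}/\sqrt{n_x!})$ times the weight of the half. It vanishes unless all $n_x\leq N$. Multiplication of $F$ by $\Phi_x$ acts on the vector $(F_{\bf n})$ as the bosonic annihilation operator ${\sf a}_x$.

In particular $\langle F\,\theta F\rangle\geq0$, and the kernel $C(x,ry)$ is positive semidefinite for $x,y$ on one side of $H$.

\medskip
No torus is reflection positive in all our mirrors, so we work directly in infinite volume. We consider three kinds of finite {\it patterns} $p$. To each pattern we attach a number $\Psi(p)\in[-\infty,\infty)$, and a count $n_H(p)$ for each mirror $H$.

\smallskip
(A) A pattern is a finite set of faces, with a factor $\exp(g\Phi_x-\bar g\Phi_y-|g|^2/2)$ for each. Here $x,y$ are the alcoves sharing the face, and $g$ is a complex number depending on the face, $|g|\leq1$. We let $\Psi=\log|\langle\text{product of the factors}\rangle|$, and $n_H$ is the number of chosen faces in $H$.

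\smallskip
(B) Fix orthogonal roots $\al,\be$. A {\it square} consists of alcoves $x,y,rx,ry$, where $x,y$ share a face normal to $\be$, and $r$ is the reflection in a face of $x$ normal to $\al$. Distinct squares are disjoint. A pattern is a finite set of squares, with a factor $\exp\bigl(s(\Phi_x\Phi_y-\Phi_{rx}\Phi_{ry})-c_0s^2\bigr)$ for each, where $s\in[-1,1]$ depends on the square and $c_0=c_0(N)$ is large. We define $\Psi$ as before. Only mirrors normal to $\al$ are used, and $n_H$ is the number of chosen squares bisected by $H$.

\smallskip
(C) A pattern is a finitely supported function $f$ from the alcoves to $[0,1]$. We let
\[
\Psi=\log\Bigl\langle\prod_v(1+f_v\phi_v)\Bigr\rangle-\sum_v\int_0^{f_v}m_{\la+t}\,dt,
\]
and $n_H$ is the number of faces in $H$ across which $f$ changes.

\begin{lem}\label{lchess}
In all three cases $\Psi(p)\leq0$ for every pattern $p$.
\end{lem}

\begin{proof}
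Put $n=\sum_Hn_H$. For a mirror $H$, let $p^+$ and $p^-$ be the symmetric patterns obtained by keeping the part of $p$ strictly on one side of $H$ and reflecting it. Then $n(p^+)+n(p^-)=2n(p)-2n_H(p)$. We claim that
\begin{equation}\label{two}
\Psi(p)\leq\tfrac12\bigl(\Psi(p^+)+\Psi(p^-)\bigr),\qquad \Psi(p)\leq c_\la\,n(p).
\end{equation}
The first inequality is the Cauchy--Schwarz inequality for \eqref{RP}, provided the factors sitting on $H$ act as contractions. In case (A) such a factor acts as $e^{-|g|^2/2}e^{-\bar g{\sf a}_x^*}e^{g{\sf a}_x}$, the unitary Weyl operator. In case (B) it acts as $e^{-c_0s^2}e^{-sB^*}e^{sB}$, with $B={\sf a}_x{\sf a}_y$, on the finite dimensional space where $n_x,n_y\leq N$. Since $e^{-sB^*}e^{sB}=1+s(B-B^*)+O(s^2)$, this is a contraction for large $c_0$. Different factors act on different tensor factors.

The second inequality follows from $\psi_\la(S)\leq\la^{-|S|}$ in cases (A) and (B). In case (C),
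\[
\Psi=\int_0^1\sum_vf_v\bigl(\psi_{\la+sf}(v)-m_{\la+sf_v}\bigr)\,ds.
\]
By locality each summand is exponentially small in the distance from $v$ to the nearest face across which $f$ changes. This proves \eqref{two}.

Suppose now that $\rho=\sup_{n(p)>0}\Psi(p)/n(p)$ is positive; it is finite by \eqref{two}. Then $\delta=\rho n-\Psi$ is non-negative and
\begin{equation}\label{delta}
\delta(p)\geq\rho\,n_H(p)+\tfrac12\delta(p^+)+\tfrac12\delta(p^-).
\end{equation}
Fix $p$ and a family of parallel mirrors $H_j$, $j\in\Z$, in their natural order. Let $p_j$ be the doubling of the part of $p$ below $H_j$. Let $\mathcal P_j$ be the set of patterns that agree with $p$ strictly below $H_{j+1}$ and are symmetric about some $H_l$ with $l>j$. It contains $p_{j+1}$.

Take $p'\in\mathcal P_j$, symmetric about $H_l$, and apply \eqref{delta} to it at $H_j$. The lower doubling is $p_j$. The upper doubling, once reflected in $H_l$, belongs to $\mathcal P_j$ again. So $\delta_*=\inf_{\mathcal P_j}\delta$ satisfies $\delta_*\geq\rho\, n_{H_j}(p)+\frac12\delta(p_j)+\frac12\delta_*$. It follows that
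\[
\delta(p_{j+1})\geq\delta_*\geq\delta(p_j)+2\rho\,n_{H_j}(p).
\]
Sum this over $j$, and apply \eqref{delta} to $p$ at a mirror above its support. We get $\delta(p)\geq\rho\sum_jn_{H_j}(p)$. For one of the $M=\binom D2$ families of mirrors this sum is at least $n(p)/M$. So $\Psi\leq\rho(1-1/M)n$ for all patterns, contradicting the definition of $\rho$.
\end{proof}

Let $\Delta=D(1-\Pi)$ be the Laplacian on the alcoves, and $(\cdot,\cdot)$ the inner product of $\ell^2$.

\begin{prop}\label{pRP}
{\rm(a)} For real $f\in\ell^2$ we have $-(qf,\Delta^{-1}qf)\leq(f,Cf)\leq(f,\Delta^{-1}f)$.

{\rm(b)} $\sum_yC(x,y)|x-y|^2\lesssim\la^{-2}$.

{\rm(c)} The limit $m=\lim_{\la\downarrow0}m_\la$ exists. For every summable function $f$ from the alcoves to $[0,1]$,
\begin{equation}\label{chess}
\log\Bigl\langle\prod_v(1+f_v\phi_v)\Bigr\rangle\leq\sum_v\int_0^{f_v}m_{\la+t}\,dt .
\end{equation}
\end{prop}

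\begin{proof}
(a) Let $h$ be real and finitely supported. For a face between $x$ and $y$, with $q_x=1$, take $g=\eps(h_x-h_y)$ in case (A). The terms linear in $\Phi$ add up to $\eps\sum_x(\Delta h)_x\Phi_x$. Expanding $\Psi\leq0$ to order $\eps^2$ and using \eqref{cov} gives $-(q\Delta h,Cq\Delta h)\leq(h,\Delta h)$. With $g=i\eps(h_x-h_y)$ the linear terms add up to $i\eps\sum_xq_x(\Delta h)_x\Phi_x$, and we get $(\Delta h,C\Delta h)\leq(h,\Delta h)$. As $C$ is bounded, both inequalities extend to $h\in\ell^2$. Take $h=(\Delta+\eps)^{-1}qf$ in the first and $h=(\Delta+\eps)^{-1}f$ in the second, and let $\eps\to0$.

(b) Let $M_{xy}$ be the number of dimers between the alcoves $x$ and $y$ in the random matching. The expectation of a product of two terms $\Phi_x\Phi_y$ is the corresponding factorial moment of the $M_{xy}$. So expanding case (B) to second order gives
\begin{equation}\label{sq}
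\Var\Bigl(\sum_{\text{squares}}s\,(M_{xy}-M_{rx,ry})\Bigr)\leq(2c_0+2N)\sum s^2 .
\end{equation}
Let $h(x)=R\chi(x/R)$, with $\chi\neq0$ smooth, radial and compactly supported. Let $U$ be the sum of $q_vh_v$ over the unmatched vertices $v$. Up to an additive constant, $U=-\sum q_x(h_x-h_y)M_{xy}$, summed over the faces.

In a square, $rx-ry=x-y$ and $q_{rx}=-q_x$. So the coefficients of $M_{xy}$ and $M_{rx,ry}$ are opposite up to $O(1/R)$. As $(\al,\be)$ varies, each face occurs in exactly $d-2$ squares as $xy$ or $rx\,ry$. Hence $U$ is a bounded number of sums as in \eqref{sq}, plus a remainder having $O(R^d)$ coefficients of size $O(1/R)$. By locality the variance of the remainder is at most $c_\la R^{d-2}$. So $\limsup_RR^{-d}\Var U\lesssim1$.

On the other hand, \eqref{HL} and \eqref{ward} give $\Var U=\frac12\la^2\sum_{x,y}C(x,y)(h_x-h_y)^2$. Divide by $R^d$ and let $R\to\infty$.

(c) Inequality \eqref{chess} is case (C), extended by locality. Apply it to a function with small value on a single alcove, and expand to second order. This gives $dm_\la/d\la\geq-Nm_\la^2\geq-N$. So $m_\la+N\la$ is monotone.
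\end{proof}

We will use two standard bounds with (a). If $f$ is supported in a ball of radius $R\geq1$, then $(f,\Delta^{-1}f)\lesssim R^2\|f\|^2$, by the Sobolev inequality. If $f$ has sum zero on every cell, then $(f,\Delta^{-1}f)\lesssim\|f\|^2$, by the Poincar\'e inequality on a cell.

Let $\tau$ be the translation by a root normal to $H$. Consider the polynomials on the side of $H$ into which $\tau$ moves, with the form $\langle F\,\theta F'\rangle$. The operator $\tau$ is symmetric for this form. It is non-negative, by reflection positivity in the next mirror. It is a contraction, because $\|\tau F\|\leq\|F\|^{1-2^{-k}}\|\tau^{2^k}F\|^{2^{-k}}$ and $\|\tau^nF\|$ is bounded in $n$. Thus
\begin{equation}\label{tau}
0\leq\tau\leq1,
\end{equation}
and so $\|(1-\tau)^k\tau^n\|\lesssim n^{-k}$. We record the consequence.

\begin{lem}\label{lspec}
Let $H'=\tau^nH$, $n\geq1$. If $F$ is supported beyond $H'$, and $F'$ on the side of $H$ away from $H'$, then
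\[
\bigl|\langle F'\,(1-\tau)^kF\rangle\bigr|\lesssim n^{-k}\,\langle F\,\theta_{H'}F\rangle^{1/2}\,\langle F'\,\theta_HF'\rangle^{1/2}.
\]
\end{lem}

\section{The scaling limits of the pair interaction}

Write $\nabla^kC(x,y)$ for any $k$-fold difference of $C(x,y)$ under translations of $y$ by roots. By translation invariance, a difference in $y$ can be moved to $x$.

\begin{prop}\label{preg}
For every $k\geq0$ we have $|\nabla^kC(x,y)|\lesssim(1+|x-y|)^{2-d-k}$.
\end{prop}

\begin{proof}
Let $S_k$ be the best constant in this inequality. It is finite for fixed $\la$, by exponential decay.

Suppose $R=|x-y|$ is large. Call $e_i-e_j$ {\it good} if the $i$th and $j$th coordinates of $y-x$ differ by at least a third of the range of all its coordinates. Every root is a sum of at most two good roots. Indeed, if $e_i-e_j$ is not good, then the largest or the smallest coordinate is far enough from both the $i$th and the $j$th.

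So we may assume that one of the $k$ differences is along a good root. Split the others into $i=\lfloor(k-1)/2\rfloor$ differences at $x$ and $j=k-1-i$ at $y$. Apply Lemma \ref{lspec} to these differences of $\Phi_x-Nm_\la$ and $\Phi_y-Nm_\la$, with mirrors about one and two thirds of the way from $x$ to $y$. The two squared norms are differences of $C$ of orders $2i$ and $2j$, at distances of order $R$. Hence
\[
S_k\lesssim\sqrt{S_{2i}S_{2j}}+S_0,
\]
the last term accounting for bounded $R$. Here $(2i,2j)$ is $(k-1,k-1)$ or $(k-2,k)$. By induction $S_k\lesssim S_0$.

Choose $x,y$ attaining at least half of $S_0$, and let $R=|x-y|$. If $R$ is bounded, apply Proposition \ref{pRP}(a) to the indicator of $\{x,y\}$ to get $S_0\lesssim1$. Otherwise, since $S_1\lesssim S_0$, we have $C(x+a,y+a')\gtrsim S_0R^{2-d}$ for all $a,a'\in Q$ of length at most a small fixed multiple of $R$. Let $f$ be the indicator of these points. As $C$ has non-negative entries,
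\[
S_0R^{d+2}\lesssim(f,Cf)\leq(f,\Delta^{-1}f)\lesssim R^{d+2}.\qedhere
\]
\end{proof}

Let $C_0=\lim_{\la\to0}C$. By Proposition \ref{preg}, every sequence $R\to\infty$ has a subsequence along which
\[
R^{d-2}C_0(x,y+a)\to K_{xy}(\xi)\qquad(x,y\in\cell,\ a\in Q,\ a/R\to\xi\neq0).
\]
The rescaled differences converge to the derivatives of $K_{xy}$, and those of order $k$ are $O(|\xi|^{2-d-k})$. Fix such a subsequence. Given a root $\al$, we write $\xi=(t,\eta)$, where $t$ is the Euclidean coordinate along $\al$ and $\eta\in\al^\perp$.

\begin{lem}\label{lform}
There are functions $K,K',K'',L$ such that
\begin{equation}\label{form}
K_{xy}=K+q_xK'+q_yK''-q_xq_yL.
\end{equation}
The functions $K$ and $L$ are even and $W_0$-invariant. For each root, the kernels $K(t+t',\eta-\eta')$ and $L(t+t',\eta-\eta')$ are positive semidefinite on $\{t>0\}$. If $L=0$, then $K'=K''=0$.
\end{lem}

\begin{proof}
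Let $f(x+a)=e(x)\chi(a/R)$ for $x\in\cell$, $a\in Q$, where $\chi$ is continuous with compact support and $e$ is a function on $\cell$. Let $f'$ be another function of this type. Suppose $e$ is orthogonal to both $1$ and $q$. Then $f$ and $qf$ have sum zero on each cell. By Proposition \ref{pRP}(a), the form $\Delta^{-1}-C$ lies between $0$ and $\Delta^{-1}+q\Delta^{-1}q$. So both it and $\Delta^{-1}$ are $O(R^d)$ on $f$ and $O(R^{d+2})$ on $f'$. By Cauchy--Schwarz, $(f,Cf')=O(R^{d+1})=o(R^{d+2})$. Hence $\sum_xe(x)K_{xy}=0$, and likewise in $y$. This gives \eqref{form}.

The symmetries follow from those of $C$. If $r$ is the reflection in $\al^\perp$, then
\[
K_{x,ry}(r\xi'-\xi)=\bigl(K+q_xK'-q_yK''+q_xq_yL\bigr)(r\xi'-\xi)
\]
is a positive semidefinite kernel in $(x,\xi)$ and $(y,\xi')$, for $t,t'>0$. Testing against $1$ and $q$ gives the positivity statements, and Cauchy--Schwarz gives the last one.
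\end{proof}

\section{Like and unlike charges interact with the same strength}

From here until the end of Section 8 we assume $m>0$. The function $L$ in \eqref{form} measures the excess of the attraction of unlike charges over the repulsion of like ones. We show that a non-zero $L$ would violate \eqref{chess}. The point requiring care is that the response to extra activity of size $\eps R^{-2}$ must be close to linear, uniformly in $R$. This is where the random path is used.

\begin{prop}\label{pL}
We have $L=0$, and so $K_{xy}=K$ for all $x,y\in\cell$.
\end{prop}

\begin{proof}
Fix a root, and let $g=R^{-2}e^{-(|t|+|\eta|)/R}$ at the point $(t,\eta)$. Its total mass $|g|=\sum_vg_v$ is of order $R^{d-2}$. For $0\leq s,s'\leq\eps$ consider the activities equal to $\la+sg$ on positive vertices and $\la+s'g$ on negative ones. We indicate them by the subscript $s,s'$. Put
\[
\sigma^\pm(u)=\sum_{q_v=\pm1}g_v\,c(u,v),\qquad
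\mathcal S^{+\pm}=\sum_{q_u=1}g_u\sigma^\pm(u),\qquad
\mathcal S^{--}=\sum_{q_u=-1}g_u\sigma^-(u).
\]
Let $\eps$ be small, and write $\delta=\eps^{1/4}+1/R+\la$.

\smallskip
{\it Step 1. Uniformly in $u$, $s$ and $s'$, we have $\sigma^\pm_{s,s'}(u)\lesssim1$ and $\psi_{s,s'}(u)=m_\la+O(\eps)$.}

For $v\neq u$, identity \eqref{visit} and Cauchy--Schwarz give
\[
\tfrac12c(u,v)\sum_{w\sim v}\psi(w)\leq\sum_{P:u\to v}\psi(P)\psi(P^-)\leq\Bigl(c(u,v)\sum_{w\sim v}c(u,w)\Bigr)^{1/2}.
\]
So if $\psi(w)$ is of order one for all $w$, then $c(u,v)\lesssim\sum_{w\sim v}c(u,w)$, and $\sigma^\pm\lesssim\sigma^\mp+1$.

By Proposition \ref{preg}, $\sigma^\pm_{0,0}\lesssim1$. By Lemma \ref{lone}(a), $\sigma^+_{s,0}\leq\sigma^+_{0,0}$. Since $|\partial_s\psi|=\sigma^+$, we get $\psi_{s,0}=m_\la+O(\eps)$, and then $\sigma^-_{s,0}\lesssim1$. Repeat the argument in $s'$, starting from $\sigma^-_{s,s'}\leq\sigma^-_{s,0}$.

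\smallskip
{\it Step 2. Let $X$ be the sum of $g$ over the random path from $u$. Then}
\begin{equation}\label{mom}
\Ex X=DN\bigl(\sigma^+(u)+\sigma^-(u)\bigr)+O(\delta),\qquad \Ex X^2\lesssim1 .
\end{equation}

The first formula follows from \eqref{visit} and Step 1, because $g$ changes by a factor $1+O(1/R)$ along an edge. For the second, the probability of visiting $w$ and later $v$ is at most
\[
\frac1{2\psi(u)}\sum_{P:u\to v,\ w\in P^-}\bigl(\psi(P)^2+\psi(P^-)^2\bigr)\lesssim c(u,w)\Bigl(c(w,v)+\sum_{v'\sim v}c(w,v')\Bigr),
\]
by \eqref{BK}. Multiply by $g_wg_v$ and sum, using Step 1.

\smallskip
{\it Step 3. We have $\mathcal S^{+-}_{s,s'}\geq\mathcal S^{+-}_{0,0}-O(\delta|g|)$.}

Let $u$ be positive. By Lemma \ref{lone}(b) and Step 1, the laws of the path from $u$ at $(0,0)$ and at $(s,0)$ are within total variation distance $O(\sqrt\eps)$. By the second moment bound, the two values of $\Ex X$ differ by $O(\eps^{1/4})$. So by \eqref{mom} the sum $\sigma^+(u)+\sigma^-(u)$ changes by $O(\delta)$. Since $\sigma^+(u)$ does not increase,
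\[
\sigma^-_{s,0}(u)\geq\sigma^-_{0,0}(u)-O(\delta).
\]
In the same way $\sigma^+_{s,s'}(u)\geq\sigma^+_{s,0}(u)-O(\delta)$ for negative $u$. The claim follows, because $\mathcal S^{+-}$ also equals $\sum_{q_u=-1}g_u\sigma^+(u)$.

\smallskip
{\it Step 4.} Let $\mathcal G(s,s')=\log\langle\prod_v(1+(z_v-\la)\phi_v)\rangle$, for the activities $z$ above. Then
\[
\partial_s^2\mathcal G=-\mathcal S^{++},\qquad\partial_{s'}^2\mathcal G=-\mathcal S^{--},\qquad\partial_s\partial_{s'}\mathcal G=\mathcal S^{+-}.
\]
Bound $\mathcal G(\eps,0)$ and $\mathcal G(0,\eps)$ from below by Lemma \ref{lone}(a), and the mixed derivative by Step~3. This gives
\[
\mathcal G(\eps,\eps)\geq\eps\,m_\la|g|+\tfrac12\eps^2\bigl(2\mathcal S^{+-}-\mathcal S^{++}-\mathcal S^{--}\bigr)_{0,0}-O(\eps^2\delta|g|).
\]
The middle bracket is $-(qg,Cqg)$. By \eqref{chess}, on the other hand,
\[
\mathcal G(\eps,\eps)\leq\eps|g|\sup_{0\leq t\leq R^{-2}}m_{\la+t}.
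\]
Divide by $\eps^2|g|$. Let $\la\to0$, then $R\to\infty$ along our subsequence, and then $\eps\to0$. Since $m_t\to m$ as $t\downarrow0$, we obtain from \eqref{form}
\[
\iint e^{-|t|-|\eta|}\,e^{-|t'|-|\eta'|}\,L(t-t',\eta-\eta')\,d\xi\,d\xi'\leq0 .
\]
By Lemma \ref{lform}, $L(t,\cdot)$ is a positive definite function for each $t\neq0$. The Fourier transform of $e^{-|\eta|}$ is strictly positive. So the integral is strictly positive unless $L=0$.
\end{proof}

\section{Proof of Theorem \ref{tA}}

We first find the integral of $\partial_tK$ over hyperplanes parallel to a mirror. It turns out to be the same for all subsequences.

\begin{lem}\label{laxis}
There is a constant $A>0$, independent of the subsequence, such that for every root and every $t>0$
\begin{equation}\label{axis}
\int_{\al^\perp}\partial_tK(t,\eta)\,d\eta=-A/2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\Sigma_n$ be the set of alcoves with $n<\al\cdot x<n+1$. These slabs are translates of one another by elements of $Q$. For $\la>0$ let $b_n$ be the average of $\sum_{y\in\Sigma_n}C(x,y)$ over $x\in\Sigma_0$, modulo $Q\cap\al^\perp$. Then $b_{-n}=b_n$. Put $\gamma_j=b_{2j+1}-b_{2j+3}$.

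Apply \eqref{tau} to $F=\sum q_x(\Phi_x-Nm_\la)$, summed over a large ball in $\Sigma_0$. After division by the number of terms, $\langle\tau^jF\,\theta F\rangle$ tends to $b_{2j+1}$. So for $j\geq0$ the $\gamma_j$ are non-negative and non-increasing.

Let $\gamma_j^\rho$ be the part of $\gamma_j$ coming from pairs $x,y$ whose projections on $\al^\perp$ are more than $\rho$ apart. By symmetry $\gamma_{-1}^\rho=0$. The difference $\gamma^\rho_j-\gamma^\rho_{j-1}$ is a sum of second differences of $C$ over part of a slab, so it is $O(1/\rho)$ by Proposition \ref{preg}. Thus
\begin{equation}\label{tail}
|\gamma_j^\rho|\lesssim(j+1)/\rho .
\end{equation}
It follows that $\gamma_0\lesssim1$, and that each $\gamma_j$ converges as $\la\to0$. The limits decrease to a number $\gamma_\infty\geq0$ as $j\to\infty$.

Take $j\sim tR/\sqrt2$ and $\rho=MR$. Then $\gamma_j-\gamma_j^\rho$, at $\la=0$, is a Riemann sum that converges to $-c_d\int_{|\eta|\leq M}\partial_tK(t,\eta)\,d\eta$, where $c_d>0$ depends only on $d$. Letting $M\to\infty$ in \eqref{tail} gives \eqref{axis} with $A=2\gamma_\infty/c_d$. The integral converges absolutely, because $K$ is even in $t$ and so
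\begin{equation}\label{dt}
|\partial_tK|\lesssim|t|\,|\xi|^{-d}.
\end{equation}

It remains to show that $\gamma_\infty>0$. By \eqref{ward}, $\sum_nb_n=Nm_\la/\la$. The function equal to $(-1)^n$ on $\Sigma_n$ has sum zero on each cell. Applying Proposition \ref{pRP}(a) to its restriction to a large union of cells gives $\sum_n(-1)^nb_n\lesssim1$. Hence
\[
\sum_{i\geq0}(i+1)\gamma_i=\sum_{j\geq0}b_{2j+1}\gtrsim\la^{-1}.
\]
By Proposition \ref{pRP}(b),
\[
\sum_{i\geq0}(i+1)^3\gamma_i\leq\sum_{j\geq0}(2j+1)^2b_{2j+1}\lesssim\la^{-2}.
\]
Split the first of these sums at $j$ and at $J>j$, and use monotonicity:
\[
\la^{-1}\lesssim j^2+J^2\gamma_j+J^{-2}\la^{-2}.
\]
Take $J$ to be a large fixed multiple of $\la^{-1/2}$, and let $\la\to0$. The limit of $\gamma_j$ is then bounded below independently of $j$.
\end{proof}

\begin{prop}\label{pK}
The Fourier transform of $K$ is $A/|k|^2$. Consequently there is a constant $A'>0$ such that, as $|x-y|\to\infty$, for fixed $a\in Q$,
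\begin{align}
C_0(x,y)&=(A'+o(1))\,|x-y|^{2-d},\label{two0}\\
C_0(x+a,y)-C_0(x,y)&=-A'(d-2)\frac{a\cdot(x-y)}{|x-y|^d}+o\bigl(|x-y|^{1-d}\bigr).\label{two1}
\end{align}
\end{prop}

\begin{proof}
Fix a root. For $t>0$ and $p\in\al^\perp$ put
\[
F(t,p)=-2\int\partial_tK(t,\eta)\,e^{-ip\cdot\eta}\,d\eta .
\]
By \eqref{dt} this is bounded, and continuous in $p$. Also $F(t,p)-F(t,0)\to0$ as $t\to0$, by dominated convergence after the substitution $\eta=t\eta'$. By \eqref{axis}, $F(t,0)=A$.

For a Schwartz function $h$ on $\al^\perp$, let $k_h(t)=\iint h(\eta)\overline{h(\eta')}K(t,\eta-\eta')\,d\eta\,d\eta'$. The kernel $k_h(t+t')$ is positive semidefinite, and $k_h(t)\to0$ as $t\to\infty$. So $k_h$ is completely monotone, by the Bernstein--Widder theorem, and hence so is $-k_h'$. Letting $|\hat h|^2$ concentrate at $p$ shows that $F(\cdot,p)$ is completely monotone. Thus
\[
F(t,p)=\int_0^\infty e^{-\zeta t}\,d\mu_p(\zeta),
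\]
where $\mu_p$ is a positive measure of total mass $A$, weakly continuous in $p$, and $\mu_0=A\delta_0$. Since $\partial_tK$ is odd in $t$, its Fourier transform in $t$ gives
\begin{equation}\label{St}
\hat K(s,p)=\int_0^\infty\frac{d\mu_p(\zeta)}{s^2+\zeta^2},\qquad s\neq0 .
\end{equation}
As this holds for every root, $\hat K$ is a positive continuous function on $E\setminus\{0\}$.

Let $J(k)=1/\hat K(k)-|k|^2/A$. This function is invariant under permutations of the coordinates, and it vanishes on the lines spanned by the roots. By Cauchy--Schwarz,
\[
\frac{\partial}{\partial(s^2)}\,\frac1{\hat K(s,p)}=\frac{\int(s^2+\zeta^2)^{-2}\,d\mu_p}{\bigl(\int(s^2+\zeta^2)^{-1}\,d\mu_p\bigr)^2}\geq\frac1A .
\]
So $J$ does not increase when two coordinates of $k$ are moved toward each other with their sum fixed. By the theorem of Hardy, Littlewood and P\'olya \cite{HLP}, $J(k)\leq J(k')$ whenever $k\neq0$ is majorized by $k'$. But for small $\eps>0$ any $k\neq0$ in $E$ majorizes $\eps\al$ and is majorized by $\al/\eps$, where $\al=(1,0,\dotsc,0,-1)$. Hence $J=0$.

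So $K$ differs from a positive multiple $A'|\xi|^{2-d}$ of the Newtonian potential by a polynomial, which is zero since $K$ decays. The limit is the same for all subsequences, which gives \eqref{two0} and \eqref{two1}.
\end{proof}

We now pass from two monomers to $n$. Write $c_0(u,v)$ for the limit of $c(u,v)$ as $\la\to0$. It equals $C_0/N^2$ when $u$ and $v$ lie over different alcoves.

\begin{prop}\label{psup}
If $\ell=\min_{i\neq j}|x_i-x_j|$ is large, then
\[
\log\omega(v_1,\dotsc,v_n)=n\log m-\sum_{i<j}\Bigl(\frac{q_iq_j\,c_0(v_i,v_j)}{m^2}+O\bigl(\ell^{1-d/2}|x_i-x_j|^{2-d}\bigr)\Bigr).
\]
\end{prop}

\begin{proof}
Let $\la>0$. For $S\subset\{v_1,\dotsc,v_n\}$ let $\psi_S=\psi(S\,\cdot)/\psi(S)$ and $c_S$ be the quantities of Section 3 for the graph $G\setminus S$. Let $u,v,w$ be distinct among the remaining $v_i$. By \eqref{HL}, and by \eqref{ell2} with the triangle inequality in $\ell^2$,
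\begin{gather}
\psi_{Sw}(u)=\psi_S(u)\Bigl(1-\frac{q_uq_w\,c_S(u,w)}{\psi_S(u)\psi_S(w)}\Bigr),\label{s1}\\
\Bigl|\sqrt{c_{Sw}(u,v)}-\sqrt{c_S(u,v)}\Bigr|\leq\frac{\sqrt{c_S(u,w)\,c_S(w,v)}}{\psi_S(w)}.\notag
\end{gather}
Note that $|u-w|\,|w-v|\geq\ell\,|u-v|/2$. So induction on $|S|$, starting from Proposition \ref{preg}, gives
\[
\psi_S(u)=m_\la+O(\ell^{2-d}),\qquad c_S(u,v)=c(u,v)+O\bigl(\ell^{1-d/2}|u-v|^{2-d}\bigr).
\]
Write $\psi(v_1\cdots v_n)=\prod_j\psi_{v_1\cdots v_{j-1}}(v_j)$, and expand each factor by repeated use of \eqref{s1}. There is one bracket for each pair $i<j$. Take logarithms and let $\la\to0$.
\end{proof}

Theorem \ref{tA} follows from Proposition \ref{psup} and \eqref{two0}, with $\kappa=A'/(Nm)^2$. \qed

\section{The entropic force}

\noindent{\it Proof of Theorem $\ref{tB}$.}
Put
\[
\mathcal E=\log\omega(v_1,\dotsc,v_n)-n\log m+m^{-2}\sum_{i<j}q_iq_j\,c_0(v_i,v_j).
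\]
By \eqref{two1}, it suffices to show that $\mathcal E$ changes by $o(R^{1-d})$ when $v_1$ is translated by $a$. Proposition \ref{psup} gives $\mathcal E=O(R^{3(2-d)/2})$ whenever all distances are of order $R$. For $d=3$ this alone is not enough, and we combine it with a bound on second differences.

Let $\al$ be a root, and let $I$ be a set of indices such that $\al\cdot\xi_i>\al\cdot\xi_j$ for all $i\in I$, $j\notin I$. Let $\mathcal E(b)$ and $\omega(b)$ be the values obtained when the monomers in $I$ are translated by $b\al$, where $|b|$ is at most a small multiple of $R$. Apply Lemma \ref{lspec} to the products of the $\phi_{v_i}$ over $I$ and over its complement, each with its mean subtracted. Choose the mirrors at distances of order $R$ from each other and from all the monomers.

For either group $S$, the squared norm is $\omega(S\cup rS)-\omega(S)^2$ in the limit $\la\to0$. This is $O(R^{2-d})$ by Proposition \ref{psup}. So the first and second differences of $\omega(b)$ are $O(R^{1-d})$ and $O(R^{-d})$. Together with Proposition \ref{preg}, this shows that the second differences of $\mathcal E(b)$ are $O(R^{-d})$. Therefore, for any small fixed $\eps>0$,
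\[
|\mathcal E(1)-\mathcal E(0)|\lesssim\frac{R^{3(2-d)/2}}{\eps R}+\eps R\cdot R^{-d}.
\]
Hence $\mathcal E(1)-\mathcal E(0)=o(R^{1-d})$.

Now suppose $\al\cdot(\xi_1-\xi_j)\neq0$ for all $j\geq2$. To translate $v_1$ by $\al$, translate all monomers with $\al\cdot\xi_j\geq\al\cdot\xi_1$ by $\al$, and then move back those with $\al\cdot\xi_j>\al\cdot\xi_1$. Each of the two moves changes $\mathcal E$ by $o(R^{1-d})$. Finally, a set of roots $e_i-e_j$ that spans $E$ is the edge set of a connected graph on $\{1,\dotsc,D\}$, so it generates $Q$. \qed

\medskip
The following is the counterpart of \cite[Theorem 8.1]{C4}.

\begin{cor}
Under the assumptions of Theorem $\ref{tB}$, let the first monomer take one step along a root $\al$, chosen with probability proportional to $\omega(v_1+\al,v_2,\dotsc,v_n)$. Its mean displacement is
\[
\frac2d\,\frac{q_1{\bf T}}{R^{d-1}}+o\Bigl(\frac1{R^{d-1}}\Bigr).
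\]
\end{cor}

\begin{proof}
The mean displacement is $\sum_\al T_\al\al\big/\sum_\al(1+T_\al)$. There are $dD$ roots, and $\sum_\al({\bf T}\cdot\al)\al=2D\,{\bf T}$.
\end{proof}

\section{Proof of Theorem \ref{tC}}

Summing \eqref{rec} with $S=\emptyset$ over the $N$ vertices above an alcove $x$, and using \eqref{cov}, we get
\begin{equation}\label{SD}
N(1-\la m_\la)=\sum_{y\sim x}\langle\Phi_x\Phi_y\rangle=DN^2m_\la^2+D\tr(C\Pi).
\end{equation}
Here $\tr B=B(x,x)$, which is a trace on the algebra of bounded $W$-invariant operators. Split $\Pi=\Pi_+-\Pi_-$ into its positive and negative parts. Since $q\Pi q=-\Pi$, the measure $\nu$ is symmetric and $q\Pi_-q=\Pi_+$. Apply Proposition \ref{pRP}(a) to $f=\Pi_\pm^{1/2}\delta_x$. This gives
\[
\tr(C\Pi)\leq2\tr(\Delta^{-1}\Pi_+)=I_d/D.
\]
Letting $\la\to0$ in \eqref{SD} proves the lower bound on $m^2$.

To estimate $I_d$, identify the alcoves with $W$. The graph becomes the Cayley graph for right multiplication by the $D$ simple reflections. The translation by a root has length $2d$ in these generators, this being the number of mirrors it crosses. Let $\Delta'$ be the Laplacian for right multiplication by the translations along three independent roots. It is a direct sum of copies of the Laplacian of $\Z^3$. By the triangle inequality, $\Delta'\leq24d^2\Delta$. The min-max principle for the trace then gives
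\begin{equation}\label{edge}
\nu\{1-t\leq u\}\leq\tr{\bf 1}[\Delta'\leq24d^2Du]\leq c_1(d^3u)^{3/2},
\end{equation}
with an absolute constant $c_1$. Hence $I_d<\infty$.

A closed walk crosses each mirror an even number of times, so its steps can be paired according to the mirror crossed. Given the pairing, the later step of each pair is determined by the walk before it, since an alcove has at most one face in a given mirror. Therefore
\[
\int t^{2k}\,d\nu\leq(2k-1)!!\,D^{-k}.
\]
The range $|t|\leq\frac12$ thus contributes at most $2D^{-1/2}$ to $I_d$. The range $\frac12<|t|\leq1-d^{-10}$ contributes at most $d^{10}2^{22}\int t^{22}d\nu=O(1/d)$. By \eqref{edge} the remaining range contributes $O(d^{-1/2})$. These constants are absolute, so $I_d\to0$. \qed

\section{Open questions}

The first question is whether $m>0$ for $d=3$ and $N=1$. Theorems \ref{tA} and \ref{tB} would then apply to tilings of space by pairs of tetrahedra, with no multiplicities.

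Second, we expect \eqref{eA} to hold for gaps of arbitrary shape, with $q_i$ the total charge of the $i$th gap and $m^n$ replaced by the product of their individual correlations. We also expect that $\omega$ and $\kappa$ do not depend on the sequence $\la\downarrow0$, and that for neutral collections $\omega$ agrees with the correlation defined by large tori, as in \cite{C4}. We have not proved these statements.

Finally, on $\Z^d$ the identities of Section 3 remain valid, but the argument of Section 4 gives reflection positivity only in the coordinate directions. These are too few for Propositions \ref{preg} and \ref{pK}, so Coulomb's law on the cubic lattice requires a further idea.

\end{document}
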